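\documentclass{amsart}

\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\supp}{\operatorname{supp}}

\title[Generic hyperbolicity under bounded noise]
{Generic hyperbolicity and dynamical bifurcations\\ for diffeomorphisms with bounded noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

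\subjclass[2020]{37H15, 37H20, 37C20 (primary), 37D25 (secondary)}

\begin{document}

\begin{abstract}
We study diffeomorphisms of a closed manifold under a fixed bounded noise, which may consist of a single scalar random variable. In every dimension and for every $1\le r\le\infty$, we prove that for a $C^r$-open and dense set of diffeomorphisms, all ergodic stationary measures have simple and non-zero Lyapunov exponents. In generic families, as long as the number of minimal invariant sets does not change, the exponents are smooth and cross zero transversally. For $r=\infty$, the same results hold for volume-preserving systems. No dominated splitting is assumed, and the noise is never perturbed.
\end{abstract}

\maketitle

\section{Introduction}

A system with bounded noise can change qualitatively in two ways. The region visited by its trajectories can change, and so can the way in which nearby trajectories approach or leave each other. A bifurcation theory has to identify the typical systems, at which such changes do not occur, and then describe the typical transitions between them. This paper does both for changes of the second kind.

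The motivating example is a diffeomorphism $f$ of $\R^d$ or of the torus with additive noise,
\begin{equation}\label{eq:add}
  x_{t+1}=f(x_t)+s_{t+1}\,,
\end{equation}
where the $s_t$ are independent and uniformly distributed in a ball of radius $\varepsilon$. The ergodic stationary measures of \eqref{eq:add} are supported on the minimal invariant sets of the set-valued map $x\mapsto\overline{B_\varepsilon(f(x))}$. Lamb, Rasmussen and Rodrigues \cite{LRR} studied the topological bifurcations in which these sets explode or disappear. Each ergodic stationary measure also has Lyapunov exponents $\lambda_1\ge\dots\ge\lambda_d$. A change of sign of one of them is the classical signature of a dynamical bifurcation, or D-bifurcation \cite{Arn}.

We consider more generally
\begin{equation}\label{eq:rds}
  x_{t+1}=\tau_{s_{t+1}}(f(x_t))
\end{equation}
on a closed manifold $X$ of dimension $d$. Here $(\tau_s)_{s\in\R^n}$ is a smooth family of diffeomorphisms, and the $s_t$ are independent with a compactly supported density. We require only that the noise moves every point, see (H1) and (H2) in Section~\ref{sec:setting}. For instance, the noise in \eqref{eq:add} may be arbitrarily small and act on one coordinate only. The noise is fixed once and for all, and only $f$ varies.

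\begin{definition}[Hyperbolicity and dynamical bifurcation]
An ergodic stationary measure is \emph{hyperbolic} if none of its Lyapunov exponents is zero, and it has \emph{simple spectrum} if its $d$ exponents are distinct. A parameter $a$ is a \emph{dynamical bifurcation value} of a family $(f_a)_{a\in A}$ if $f_a$ has an ergodic stationary measure that is not hyperbolic.
\end{definition}

The main result is that every noise of this kind makes hyperbolicity open and dense.

\begin{theorem}\label{thm:main}
Let $1\le r\le\infty$. For all $f$ in an open and dense subset of $\mathrm{Diff}^r(X)$, the system \eqref{eq:rds} has finitely many ergodic stationary measures, and each of them is absolutely continuous, is hyperbolic and has simple spectrum.

If $d\ge2$ and the noise preserves volume, then the same holds for an open and dense set of volume-preserving $C^\infty$ diffeomorphisms.
\end{theorem}

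For $r\ge2$, known results then leave two possibilities on each minimal invariant set. If $\lambda_1<0$, the sample measures have finite support \cite{LeJ}. If $\lambda_1>0$, they are SRB measures of positive entropy \cite{LY}, now without zero exponents. In the absence of noise, by contrast, there are open sets of diffeomorphisms with non-hyperbolic ergodic measures \cite{BBD}, and open sets of conservative ones whose exponents vanish on a set of positive volume \cite{Yoc}.

The second result describes the transitions between hyperbolic systems.

\begin{theorem}\label{thm:one}
In a generic smooth one-parameter family $(f_a)$, every ergodic stationary measure has simple spectrum at every parameter. On the open and dense set of parameters where the number of minimal invariant sets is locally constant, the exponents are $C^\infty$ functions of $a$. In this set, the dynamical bifurcation values are isolated, and at each of them, a simple exponent crosses zero with non-zero speed.
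\end{theorem}

In particular, the exponents remain smooth through an explosion that leaves the number of minimal invariant sets unchanged. Theorem~\ref{thm:fam} gives the full statement for any number of parameters, including the conservative case. It also shows that in generic one-parameter families, dynamical bifurcation values can accumulate only where two minimal invariant sets merge. We make no claim about that situation. A third result, Theorem~\ref{thm:flex}, says that the spectrum can be moved through an open set while the minimal invariant set stays exactly the same.

The proofs rest on a response formula. If $f$ is composed with a diffeomorphism $h$ that has been shrunk into a ball of radius $\delta$, then the spectrum changes by $\delta^d\int\Psi(Dh)\,dx$ to leading order, in the sense of Taylor coefficients. The function $\Psi$ on $\GL_d(\R)$ is not explicit. However, if an exponent did not respond, the corresponding component of $\Psi$ would be a formal null Lagrangian (cf.~\cite{BCO}), and its Taylor series would generate a finite-dimensional representation of $\mathfrak{sl}_d$. We show that for $d\ge2$, a central element of the enveloping algebra acts on this representation with a non-trivial Jordan block, which is impossible.

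Finiteness and stability of stationary measures under bounded noise were studied in \cite{Ara,ZH}. More recent work describes minimal invariant sets through their boundaries \cite{KLR,LRT}. For Lyapunov exponents, criteria in the tradition of Furstenberg \cite{Fur,Led,Bax} show that $\lambda_1>\lambda_d$ unless there is an invariant structure. For conservative systems this gives $\lambda_1>0>\lambda_d$; see \cite{DLG} for additive noise and \cite{BXY} for quantitative bounds. The preprint \cite{Pre} obtains simple spectrum and non-zero extremal exponents for an open and dense set of \emph{laws} of conservative diffeomorphisms. Such arguments separate exponents from each other. They do not separate from zero an intermediate exponent, or an exponent of a dissipative system. Indeed, symmetric conservative random walks in odd dimensions always have a zero exponent, as noted in \cite{DDZ}.

The removal of zero exponents by a second-order perturbation goes back to Shub and Wilkinson \cite{SW}. It was developed in \cite{Rue,Dol,BB,SVV}, and related perturbations give flexibility of the spectrum in \cite{BKR}. We borrow from this line of work the idea of concentrating a perturbation in a small ball, but its arguments depend on a dominated splitting, which is not available here. Other ingredients are also known in substance. Section~\ref{sec:min} is a Doeblin argument, the entropy formula for the gaps between exponents is that of \cite{Led,Bax,Les}, smooth densities on projective bundles appear in \cite{LSSW}, and differentiation with loss of derivatives follows \cite{GL}. To our knowledge, the response formula, its algebraic analysis and the three main results are new.

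\section{Random diffeomorphisms}\label{sec:setting}

Let $X$ be a closed connected Riemannian manifold of dimension $d\ge1$. We always use charts in which the volume is Lebesgue measure. The \emph{noise} consists of a smooth family $(\tau_s)_{s\in\R^n}$ of diffeomorphisms of $X$ and a probability measure $\kappa$ on $\R^n$ with the following properties.
\begin{itemize}
\item[(H1)] $\kappa$ is absolutely continuous and has compact support.
\item[(H2)] For every $x\in X$, one has $\partial_s\tau_s(x)\ne0$ for $\kappa$-almost all $s$.
\end{itemize}
By the implicit function theorem, these conditions imply
\begin{equation}\label{eq:atom}
  \kappa\{s:\tau_s(x)=x'\}=0\quad\text{for all }x,x'\in X\,.
\end{equation}

We treat two cases together. In the \emph{general case}, $\cD=\mathrm{Diff}^\infty(X)$ and $\cS=\R^d$. In the \emph{conservative case}, $d\ge2$, every $\tau_s$ preserves volume, $\cD$ is the space of volume-preserving $C^\infty$ diffeomorphisms, and $\cS=\{\lambda\in\R^d:\sum_k\lambda_k=0\}$.

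The general case covers \eqref{eq:add} on $\R^d$ in the following sense. By the disc theorem, the restriction of $f$ to a neighbourhood of a closed ball extends to a diffeomorphism of a large torus, and small perturbations can be transferred in both directions by a cut-off. Hence Theorem~\ref{thm:main} holds for the stationary measures supported in any given ball.

The group $\GL_d=\GL_d(\R)$ acts on the right on the bundle of frames $z=(z_1,\dots,z_d)$ of $TX$. The quotient by the upper triangular matrices is the \emph{flag bundle} $\pi:Y\to X$, and the quotient by the scalar matrices is denoted by $Z$. A diffeomorphism acts on these bundles through its derivative, and we use the same letter for all these actions. On each of the spaces, put
\[
  P_fu=\int u\circ\tau_s\circ f\,d\kappa(s)\,.
\]
A probability measure $\nu$ is \emph{stationary} if $P_f^*\nu=\nu$. A stationary measure on $Y$ that projects to $\mu$ is called a \emph{lift} of $\mu$. We write $\nu(u)=\int u\,d\nu$.

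Let $\alpha_k(z)$ be the logarithm of the distance from $z_k$ to the span of $z_1,\dots,z_{k-1}$, and let $\alpha=(\alpha_1,\dots,\alpha_d)$. Then
\begin{equation}\label{eq:equiv}
  \alpha_k(zU)=\alpha_k(z)+\log|U_{kk}|\quad\text{for all upper triangular }U\in\GL_d\,.
\end{equation}
Therefore $c_f:=P_f\alpha-\alpha$ is a function on $Y$. We write $\lambda(\mu)=(\lambda_1,\dots,\lambda_d)$ for the spectrum of an ergodic stationary measure $\mu$ on $X$.

\begin{lemma}\label{lem:lift}
Let $f$ be a $C^1$ diffeomorphism and $\mu$ an ergodic stationary measure.
\begin{itemize}
\item[(i)] There is a lift $\nu$ of $\mu$ with $\nu(c_f)=\lambda(\mu)$.
\item[(ii)] Every absolutely continuous ergodic lift $\nu$ satisfies $\nu(c_f)=\lambda(\mu)$.
\item[(iii)] If $\mu$ has simple spectrum, it has at most one absolutely continuous ergodic lift.
\end{itemize}
\end{lemma}

\begin{proof}
We apply Oseledets' theorem to the exterior powers of the derivative. For $\mu$-almost all $x$ and almost all noise sequences, there is a set of flags over $x$ of full Lebesgue measure along whose orbits $\alpha$ grows at the rate $\lambda(\mu)$. If the spectrum is simple, the orbits of any two flags in this set are asymptotic.

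For (i), start from $\mu$ times normalised Lebesgue measure on the fibres, and take a weak limit of the Ces\`aro averages of its iterates. Birkhoff's theorem gives (ii). In (iii), two such lifts have typical orbits that are asymptotic, so they coincide.
\end{proof}

\section{Minimal invariant sets and stationary measures}\label{sec:min}

The set-valued map associated with \eqref{eq:rds} is $F(x)=\{\tau_s(f(x)):s\in\supp\kappa\}$. As in \cite{LRR}, a \emph{minimal invariant set} is a non-empty compact set with $F(M)=M$ that has no proper subset of the same kind. These are also the minimal non-empty compact sets with $F(M)\subset M$.

Fix $m=d^2+d$. For $\omega=(s_1,\dots,s_m)\in\R^{mn}$, write $f_\omega=\tau_{s_m}\circ f\circ\dots\circ\tau_{s_1}\circ f$. We call a $C^1$ diffeomorphism $f$ \emph{accessible} if for every $x\in X$, the map $\omega\mapsto f_\omega(x)$ is a submersion at some point of $\supp\kappa^m$. By compactness, this condition is $C^1$-open. Let $N(f)$ be the number of ergodic stationary measures of $f$.

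\begin{proposition}\label{prop:doeblin}
Let $f$ be accessible. Then $N(f)$ is finite, and the ergodic stationary measures are absolutely continuous. Their supports are pairwise disjoint and are exactly the minimal invariant sets.

If $g_i\to f$ in $C^1$, then $N(g_i)\le N(f)$ for large $i$. If $N(g_i)=N(f)$ for all $i$, then every weak limit of ergodic stationary measures of the $g_i$ is an ergodic stationary measure of $f$.
\end{proposition}

\begin{proof}
We claim that there is $\eta>0$ such that, for $g$ close to $f$ and points $x,x'$ at distance less than $\eta$, the laws of $g_\omega(x)$ and $g_\omega(x')$ are not mutually singular. Otherwise there are counterexamples with $g_i\to f$ and $x_i,x_i'\to x$. Choose a point of $\supp\kappa^m$ at which $\omega\mapsto f_\omega(x)$ is a submersion. Add linear coordinates to make this map a diffeomorphism on a small ball around that point. The corresponding maps for $(g_i,x_i)$ and $(g_i,x_i')$ converge to it in $C^1$. Hence the images of the restriction of $\kappa^m$ to the ball converge in total variation; this follows from the change of variables formula, after approximating the density in $L^1$ by continuous functions. Both laws thus dominate measures that converge in total variation to one non-zero measure, a contradiction.

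Distinct ergodic stationary measures are mutually singular. By the claim, their supports are at distance at least $\eta$, for all $g$ close to $f$. In particular, there are finitely many of them. Each support is forward invariant, and each non-empty compact forward invariant set carries an ergodic stationary measure. So the supports are the minimal invariant sets.

The operator $P_f^*$ preserves absolute continuity, so the singular part of a stationary measure is fixed by it. This part vanishes, since the law of $f_\omega(x)$ has a non-zero absolutely continuous part for every $x$.

Finally, weak limits of distinct ergodic measures of the $g_i$ are stationary for $f$ and have supports at distance at least $\eta$. They are therefore convex combinations of disjoint collections of ergodic measures of $f$. This gives the last two assertions.
\end{proof}

\section{Generic regularity on the frame bundle}

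Let $f\in\cD$. A pair $(x,\omega)$ is \emph{regular} if $\omega'\mapsto f_{\omega'}(z)\in Z$ is a submersion at $\omega$ for one, and hence every, $z\in Z$ over $x$. Otherwise it is \emph{singular}. We call $f$ \emph{regular} if for every $x$, the pair $(x,\omega)$ is regular for $\kappa^m$-almost all $\omega$. Regular maps are accessible.

Let $A$ be a manifold of dimension $p\ge0$, and let $\cF$ be the space of smooth families $(f_a)_{a\in A}$ in $\cD$ with the compact-open $C^\infty$ topology. This is a Polish space. We will use the following criterion twice.

\begin{lemma}\label{lem:baire}
Let $C$ be a manifold and $\cB\subset\cF\times C$. Suppose that every point of $\cB$ has a neighbourhood $\cV\times K$, with $\cV$ open and $K$ compact, in which $\cB$ is contained in a relatively closed set whose projection to $\cV$ has empty interior. Then the projection of $\cB$ to $\cF$ is meagre.
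\end{lemma}

\begin{proof}
These projections are closed in $\cV$, since $K$ is compact. Countably many of the neighbourhoods cover $\cB$.
\end{proof}

\begin{proposition}[Generic regularity]\label{prop:reg}
For a residual set of families in $\cF$, the map $f_a$ is regular for every $a\in A$.
\end{proposition}

\begin{proof}
For $d=1$ one has $Z=X$, and (H2) suffices. Let $d\ge2$, and put $D=\dim Z=m-1$ and $q=p+d+mn+1$.

\emph{Step 1: jets.} A tangent vector to $Z$ over $x$ is the $1$-jet at $x$ of a vector field, modulo the jets with zero value and scalar derivative. Let $\cJ$ be the connected Lie group of $2$-jets of volume- and orientation-preserving local diffeomorphisms that fix $0\in\R^d$. We claim that $\cJ$ acts transitively on the classes of $1$-jets with non-zero value.

Using $\SL_d$, we may take the value to be the first unit vector. Let $W$ be a divergence-free homogeneous quadratic field. The jet of $x+W(x)$ changes the derivative of our vector field by the linear map $-\partial_1W$. Every trace-free matrix $G$ has the form $\partial_1W$: take
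\[
  W(x)=\int_0^{x_1}G\,(t,x_2,\dots,x_d)^T\,dt+W'(x_2,\dots,x_d)\,,
\]
where $W'$ cancels the divergence of the first term, which is a linear form in $x_2,\dots,x_d$. This proves the claim. Note that every one-parameter subgroup of $\cJ$ is realised by the flow of a divergence-free field with arbitrarily small support, since $d\ge2$.

\emph{Step 2: reduction to finitely many orbits.} Given $a$, $x$ and $\omega^1,\dots,\omega^q\in\R^{mn}$, let $x^i_j$ be the $j$-th point of the orbit of $x$ under $f_a$ with noise $\omega^i=(s^i_1,\dots,s^i_m)$. Call the tuple $(\omega^i)$ \emph{separated} if
\begin{itemize}
\item the points $x$ and $x^i_j$, for $1\le i\le q$ and $1\le j\le D$, are all distinct, and
\item $\partial_s\tau_s(f_a(x^i_j))\ne0$ at $s=s^i_{j+1}$, for the same indices.
\end{itemize}
This is an open condition. By (H2) and \eqref{eq:atom}, it holds almost surely.

Suppose that for some $(a,x)$, the set of singular $\omega$ has positive $\kappa^m$-measure. Choose a separated tuple of Lebesgue density points of this set, and approximate it closely by a tuple $(\sigma^i)$ with rational coordinates. Then there is a small $\omega$ such that $(\omega+\sigma^i)$ is separated and all the pairs $(x,\omega+\sigma^i)$ are singular. It therefore suffices to fix $(\sigma^i)$ and to show that for a generic family, this happens at no point $(a,x,\omega)$ of $C=A\times X\times\R^{mn}$.

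\emph{Step 3: perturbation.} Suppose that it happens for some family at some point of $C$. Choose disjoint small balls around the $x^i_j$ that stay away from $x$. We replace $f_a$ by $f_a\circ h$, where $h$ preserves volume, is supported in these balls and fixes their centres. The $q$ orbits do not change.

For each $i$ and $j$, choose a direction of $s^i_{j+1}$ that moves $x^i_{j+1}$. Differentiating the $i$-th orbit in $Z$ in these directions, and pulling back to time $0$, gives $D$ tangent vectors to $Z$. Their determinant $\Delta_i$ vanishes whenever $(x,\omega+\sigma^i)$ is singular. The $j$-th vector depends only on the $2$-jets of $h$ at $x^i_1,\dots,x^i_j$. By Step~1, the last of these jets can make it any vector with non-zero projection to $TX$. Choosing the jets successively, we can make $\Delta_i\ne0$. So $\Delta_i$ is a non-zero analytic function on the connected group $\cJ^D$, and it vanishes to a finite order $l_i$ along some one-parameter subgroup.

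Realise these $q$ subgroups by flows, with independent times $b_1,\dots,b_q$, and call the resulting map $h_b$. For nearby families, nearby points of $C$ and small $b$, the $i$-th orbit still passes through the same balls. Hence $\Delta_i$ depends on $b$ only through $b_i$, and $\partial_{b_i}^{l_i}\Delta_i\ne0$. At a zero of $\Delta_i$, there is thus $l<l_i$ with $\partial_{b_i}^l\Delta_i=0\ne\partial_{b_i}^{l+1}\Delta_i$. By the implicit function theorem, the common zeros of $\Delta_1,\dots,\Delta_q$ lie in countably many graphs of smooth maps from open subsets of $C$ to $\R^q$. Since $q>\dim C$, almost every small $b$ admits no common zero near the given point of $C$. Now Lemma~\ref{lem:baire} applies.
\end{proof}

\section{Smooth densities and simple spectrum}

We fix a smooth volume on $Y$ and identify absolutely continuous measures with their densities. Then $L_g:=P_g^*$ is the adjoint of $P_g$ on $L^2(Y)$.

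Choose finitely many vector fields that span $TY$, and multiply them by $\delta\in(0,1]$. Add finitely many vector fields that span the kernel of $D\pi$. Let $\|u\|_{l,\delta}^2$ be the sum of the squared $L^2$ norms of all derivatives of $u$ of order at most $l$ along these fields. For every $\delta$, this is a Hilbert norm on the Sobolev space $H^l(Y)$. A bound on $H^l$ is called \emph{uniform} if it holds in these norms with a constant independent of $\delta$. Diffeomorphisms of $X$ preserve the fibres of $Y$, so they act uniformly boundedly on $H^l$, and so do $P_g$ and $L_g$. The parameter $\delta$ is needed only in Proposition~\ref{prop:resp}.

\begin{lemma}\label{lem:split}
Let $f$ be regular and $l\ge0$. For $g$ in a neighbourhood of $f$ in $\cD$, one has $P_g^m=S_g+R_g$ on $Y$, with the following properties.
\begin{itemize}
\item[(i)] $S_g$ has a smooth kernel, which depends continuously on $g$.
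\item[(ii)] $R_g$ has norm at most $1/2$ on $C(Y)$ and on $L^2(Y)$.
\item[(iii)] The Neumann series of $R_g$ and $R_g^*$ converge on $H^l$, with uniform bounds independent of $g$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\eta>0$, and let $k$ be the density of $\kappa^m$. Choose a smooth probability density $\tilde k$, supported in a ball independent of $\eta$, with $\|k-\tilde k\|_{L^1}<\eta/2$. The set of regular pairs is open. By a partition of unity in $x$, there is a smooth function $0\le\theta(x,\omega)\le1$ with compact support in this set such that $\int(1-\theta)\,d\kappa^m<\eta/2$ for all $x$. Put
\[
  S_gu(y)=\int\theta(\pi y,\omega)\tilde k(\omega)\,u(g_\omega y)\,d\omega\,.
\]
For $g$ close to $f$, the map $(y,\omega)\mapsto(y,g_\omega y)$ is a submersion on the support of the weight. This gives (i).

The remainder $R_g$ has the weight $v=k-\theta\tilde k$, which satisfies $|v|\le k+\tilde k$ and $\int|v|\,d\omega<\eta$ for all $x$. So its norm on $C(Y)$ is at most $\eta$. By the Cauchy--Schwarz inequality, the operator with weight $|v|$ has $L^2$ norm at most $C\sqrt\eta$, and so has its adjoint. When we differentiate $R_gu$, each term of top order in $u$ is bounded pointwise by this operator applied to the derivatives of $u$. The terms in which $\theta$ is differentiated have lower order. The same holds for $R_g^*$. Hence both operators satisfy
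\[
  \|Ru\|_{j,\delta}\le C\sqrt\eta\,\|u\|_{j,\delta}+C_\eta\|u\|_{j-1,\delta}\quad\text{for }0\le j\le l\,,
\]
where the last term is absent for $j=0$, the constants do not depend on $\delta$ or $g$, and $C$ does not depend on $\eta$. Choose $\eta$ small and then $t>0$ small. Both operators then have norm at most $1/2$ in the norm $\sum_{j\le l}t^j\|\cdot\|_{j,\delta}$.
\end{proof}

A stationary measure $\nu$ of $g$ on $Y$ satisfies $\nu=\sum_{i\ge0}(R_g^*)^iS_g^*\nu$, so it has a density in $H^l$. For $g=f$, this holds for every $l$.

\begin{proposition}\label{prop:simple}
Let $f$ be regular. Every ergodic stationary measure on $X$ has simple spectrum and a unique lift. The measure and its lift have $C^\infty$ densities.
\end{proposition}

\begin{proof}
We have just seen that all lifts have smooth densities. Let $\nu$ be an ergodic lift and $1\le k<d$. Forgetting the $k$-th subspace of a flag $V_1\subset\dots\subset V_d$ gives a circle bundle $y\mapsto\bar y$, whose fibre is the projective line of $V_{k+1}/V_{k-1}$. Let $\nu_{\bar y}$ be the conditional measures of $\nu$, and let $\beta$ be their density with respect to arc length. Since the densities of $\nu$ and of its projection $\bar\nu$ are bounded, $\log\beta$ is $\nu$-integrable.

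Let $J_s(y)$ be the derivative of $\tau_sf$ along the circle. Then $\log J_s$ is the increment of $\alpha_{k+1}-\alpha_k$. By Lemma~\ref{lem:lift}(ii) and stationarity,
\[
  \lambda_k-\lambda_{k+1}=\iint\log\frac{\beta(y)}{\beta(\tau_sfy)J_s(y)}\,d\nu(y)\,d\kappa(s)\,.
\]
The right-hand side is the mean relative entropy of $(\tau_sf)_*\nu_{\bar y}$ with respect to $\nu_{\tau_sf\bar y}$.

Suppose that it is zero. Then $(f_\omega)_*\nu_{\bar y}=\nu_{f_\omega\bar y}$ for $\bar\nu$-almost all $\bar y$ and $\kappa^m$-almost all $\omega$. Fix such a $\bar y$, and fix $z\in Z$ above it. The $k$-th and $(k+1)$-st vectors of any $z'\in Z$ identify the corresponding circle with $\R P^1$, and so turn its conditional measure into a probability measure $\sigma(z')$ on $\R P^1$. The set $E=\{z':\sigma(z')=\sigma(z)\}$ contains $f_\omega z$ almost surely. The law of $f_\omega z$ is absolutely continuous by regularity, so $E$ has positive volume.

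On the other hand, let $\SL_2$ act on the $k$-th and $(k+1)$-st vectors. For each $z'$, the set $\{G\in\SL_2:z'G\in E\}$ is empty or a coset of the stabiliser of $\sigma(z)$. This stabiliser is a proper closed subgroup, so it has Haar measure zero. By Fubini's theorem, $E$ has volume zero, a contradiction.

Thus the spectrum is simple, and the lift is unique by Lemma~\ref{lem:lift}(iii).
\end{proof}

Let $f$ be regular, with minimal invariant sets $M_1,\dots,M_N$. Let $\nu^1,\dots,\nu^N$ be the lifts of their measures, with densities $\rho^1,\dots,\rho^N$. We abbreviate $P=P_f$ and $L=L_f$.

By Lemma~\ref{lem:split}, $P^m$ is a norm limit of compact operators on $L^2$, and its generalised eigenvectors for the eigenvalue $1$ are smooth. Since $P$ is a contraction in the supremum norm, this eigenvalue of $P$ is semisimple. The fixed vectors of $L$ are spanned by the $\rho^j$. So the spectral projection of $P$ at $1$ is
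\[
  \Pi u=\sum_j\nu^j(u)\,\chi^j
\]
with smooth functions $\chi^j$. For smooth $u$, one has $u-\Pi u=(I-P)\varphi$ with $\varphi$ smooth, so the Ces\`aro averages of $P^iu$ converge uniformly to $\Pi u$. As $\nu^j$ is the only stationary measure over $M_j$, we obtain
\begin{equation}\label{eq:proj}
  \Pi u=\nu^j(u)\quad\text{on }\pi^{-1}(M_j)\,.
\end{equation}

\begin{lemma}\label{lem:inv}
Let $l\ge0$. For $g$ in a neighbourhood of $f$, the operator $T_g=I-P_g+\Pi$ and its adjoint are invertible on $H^l$, with uniform bounds independent of $g$.
\end{lemma}

\begin{proof}
Consider $L^2$ first. The operator $T_f$ is invertible by the above. Since $P_g^m$ has essential norm less than $1$, the operator $T_g$ is Fredholm of index $0$. If the assertion fails, there are $g_i\to f$ and unit vectors $u_i$ with $T_{g_i}u_i\to0$. Since $L_{g_i}\to L$ strongly, every weak limit of $u_i$ lies in $\ker T_f=0$. Hence $\Pi u_i\to0$ and $S_{g_i}u_i\to0$. It follows that $(I-P_{g_i}^m)u_i\to0$ and then $(I-R_{g_i})u_i\to0$, contradicting $\|R_{g_i}\|\le1/2$.

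Now let $T_gu=v$ with $v\in H^l$. Then
\[
  (I-R_g)u=S_gu+(I+P_g+\dots+P_g^{m-1})(v-\Pi u)\,,
\]
and Lemma~\ref{lem:split}(iii) gives the bound on $H^l$. The adjoint is treated in the same way.
\end{proof}

\section{Dependence of Lyapunov exponents on parameters}

We keep the regular map $f$ and the notation above. Choose $y_j\in Y$ with $\rho^j(y_j)>0$, and put $p_j=\pi(y_j)\in M_j$. The next proposition continues the spectrum of $M_j$ to all nearby maps, whether or not $M_j$ explodes or disappears.

\begin{proposition}[Continuation of the spectrum]\label{prop:cont}
There are a neighbourhood $\cU$ of $f$ in $\cD$ and, for $g\in\cU$, continuous functions $\rho^j_g$ on $Y$ and vectors $\lambda^j(g)\in\R^d$ with the following properties.
\begin{itemize}
\item[(i)] Every minimal invariant set of $g\in\cU$ contains at least one of the points $p_1,\dots,p_N$. If it contains only $p_j$, then its stationary measure has spectrum $\lambda^j(g)$ and a lift with density $\rho^j_g$.
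\item[(ii)] For any $l$, after shrinking $\cU$, both $\rho^j_g\in H^l$ and $\lambda^j(g)$ are of class $C^l$ along every smooth family in $\cU$. Their derivatives up to order $l$ depend continuously on the family.
\end{itemize}
\end{proposition}

\begin{proof}
Let $E_g$ be the span of the functions $(T_g^*)^{-1}\rho^j$. A stationary density $\rho$ of $g$ satisfies $T_g^*\rho=\Pi^*\rho$, so it belongs to $E_g$. One has
\[
  (T_g^*)^{-1}\rho^j-\rho^j=(T_g^*)^{-1}(L_g-L)\rho^j\,,
\]
which tends to $0$ in every $H^l$ as $g\to f$, and hence uniformly. Also $\rho^j(y_i)=0$ for $i\ne j$. So for $g$ close to $f$, evaluation at $(y_1,\dots,y_N)$ is an isomorphism $E_g\to\R^N$. Moreover, $E_g$ has a unique element $\rho^j_g$ with integral $1$ that vanishes at $y_i$ for all $i\ne j$. Define $\lambda^j(g)=\int c_g\,\rho^j_g$.

The stationary measure of a minimal invariant set of $g$ has an ergodic lift. Its density is continuous and lies in $E_g$, so it is non-zero at some $y_i$, and the set contains $p_i$. If the set contains only $p_j$, the density is $\rho^j_g$. Together with Lemma~\ref{lem:lift}(ii), this proves (i).

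Along a smooth family, $L_g$ is of class $C^i$ as an operator from $H^{l+i+1}$ to $H^l$. By Lemma~\ref{lem:inv}, the inverses of $T_g^*$ are bounded on any prescribed finite range of Sobolev spaces. The identity
\[
  (T_g^*)^{-1}-(T_{g'}^*)^{-1}=(T_g^*)^{-1}(L_g-L_{g'})(T_{g'}^*)^{-1}
\]
shows inductively that $(T_g^*)^{-1}$ can be differentiated, with a bounded loss of Sobolev order at each step. Its derivatives are sums of products of $(T_g^*)^{-1}$ and derivatives of $L_g$, so they are continuous in the family, again with a bounded loss. Since the $\rho^j$ are smooth, (ii) follows.
\end{proof}

Now fix $j$, and write $M=M_j$, $\rho=\rho^j$ and $\lambda=\lambda^j$. Define a smooth $\R^d$-valued function on the frame bundle by
\[
  \Phi=\alpha+T_f^{-1}(c_f-\Pi c_f)\,.
\]
Its components satisfy \eqref{eq:equiv}. One has $P\Phi-\Phi=\Pi c_f$, so by \eqref{eq:proj},
\begin{equation}\label{eq:poisson}
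  P\Phi=\Phi+\lambda(f)\quad\text{over }M\,.
\end{equation}

Choose a chart centred at $p_j$. In it, frames are pairs $(x,z)\in\R^d\times\GL_d$ and flags are pairs $(x,u)$. We may assume that the volume on $Y$ is a product $dx\,du$ over this chart. Put
\[
  \Psi(G)=\int\big(\Phi(0,Gz)-\Phi(0,z)\big)\rho(0,u)\,du\quad\text{for }G\in\GL_d\,,
\]
where $z\in\mathrm{SO}(d)$ represents the flag $u$. Note that $\varrho:=\int\rho(0,u)\,du>0$.

A \emph{local family} is a smooth family $h_b$ of diffeomorphisms of $\R^d$, defined for $b$ near $0$ in a Euclidean space, with $h_0=\id$ and with supports in a compact subset of the open unit ball. In the conservative case, we use only volume-preserving local families. Define
\[
  \cI(h_b)=\int_{\R^d}\Psi(Dh_b(x))\,dx\qquad\text{and}\qquad h_b^\delta(x)=\delta\,h_b(x/\delta)\,.
\]
For small $\delta$, we regard $h_b^\delta$ as a diffeomorphism of $X$ supported in the ball $B_\delta$ of the chart. The density of the stationary measure of $M$ is positive on $\overline{B_\delta}$, so $\overline{B_\delta}\subset M$.

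\begin{proposition}[Response formula]\label{prop:resp}
For every local family and every multi-index $\gamma\ne0$,
\[
  \lim_{\delta\to0}\delta^{-d}\,\partial_b^\gamma\lambda(f\circ h_b^\delta)\big|_{b=0}=\partial_b^\gamma\,\cI(h_b)\big|_{b=0}\,.
\]
For fixed small $\delta$ and all small $b$, the set $M$ is a minimal invariant set of $f\circ h_b^\delta$, with spectrum $\lambda(f\circ h_b^\delta)$.
\end{proposition}

\begin{proof}
Write $f_b=f\circ h_b^\delta$ and $\rho_b=\rho^j_{f_b}$. Since $h_b^\delta(M)=M$, the set $M$ is invariant for $f_b$, and it contains a minimal invariant set $M'$ of $f_b$. By Proposition~\ref{prop:cont}(i), the measure of $M'$ has spectrum $\lambda(f_b)$ and a lift with density $\rho_b$. For small $b$, this density is uniformly close to $\rho$, so $B_\delta\subset M'$. Then $h_b^\delta(M')=M'$, so $M'$ is invariant for $f$, and $M'=M$.

By stationarity, $\lambda(f_b)=\int(P_{f_b}\Phi-\Phi)\rho_b$. Since $P_{f_b}\Phi=(P\Phi)\circ h_b^\delta$, equation \eqref{eq:poisson} gives the exact identity
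\begin{equation}\label{eq:exact}
  \lambda(f_b)-\lambda(f)=\int_Y\psi_b\,\rho_b\,,\qquad\text{where }\psi_b=\Phi\circ h_b^\delta-\Phi\,.
\end{equation}
The function $\psi_b$ on $Y$ is supported over $B_\delta$, and
\[
  \psi_b(\delta x,u)=\Phi\big(\delta h_b(x),Dh_b(x)z\big)-\Phi(\delta x,z)\,.
\]
Therefore $\delta^{-d}\int\psi_b\,\rho\to\cI(h_b)$ together with all derivatives in $b$. Moreover, each $b$-derivative of $\psi_b$ has $L^2$ norm $O(\delta^{d/2})$. Put $\rho^{(\gamma)}=\partial_b^\gamma\rho_b|_{b=0}$. By the Leibniz rule in \eqref{eq:exact}, it remains to prove that
\begin{equation}\label{eq:small}
  \|\rho^{(\gamma)}\|_{l,\delta}=o(\delta^{d/2})\quad\text{for all }\gamma\ne0\text{ and }l\ge0\,.
\end{equation}

We use induction on $|\gamma|$. Let $H_b$ be the push-forward of densities by $h_b^\delta$, so that $\rho_b=LH_b\rho_b$. Differentiation gives
\[
  (I-L)\rho^{(\gamma)}=Lv\,,\qquad v=\sum_{\gamma'<\gamma}\binom{\gamma}{\gamma'}\big(\partial_b^{\gamma-\gamma'}H_b\big|_{b=0}\big)\rho^{(\gamma')}\,.
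\]
In the coordinates $(x/\delta,u)$, the operators in this sum are differential operators that do not depend on $\delta$, with coefficients supported over the unit ball. So $v$ is supported over $B_\delta$, and $\|v\|_{l,\delta}=O(\delta^{d/2})$ for all $l$. Here we use the smoothness of $\rho$ for the term $\gamma'=0$, and the induction hypothesis for the others.

By \eqref{eq:proj}, $\Pi^*\rho_b$ does not depend on $b$. Hence $\Pi^*\rho^{(\gamma)}=0$ and $\rho^{(\gamma)}=(T_f^*)^{-1}Lv$. Now $Lv$ is the average of the functions $(\tau_sf)_*v$, and two of these are orthogonal whenever their supports are disjoint. Thus
\[
  \|Lv\|_{l,\delta}^2\le C\,\|v\|_{l,\delta}^2\;(\kappa\otimes\kappa)\big\{(s,s'):\tau_sf(B_\delta)\cap\tau_{s'}f(B_\delta)\ne\emptyset\big\}\,.
\]
The last factor tends to $0$ with $\delta$, by \eqref{eq:atom}. The uniform bound in Lemma~\ref{lem:inv} now gives \eqref{eq:small}.
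\end{proof}

\section{Non-vanishing of the response}

The following proposition is the central step. It uses nothing about the dynamics except the transformation rule \eqref{eq:equiv} for $\Phi$ and the inequality $\varrho>0$. A smooth function is \emph{flat} at a point if its Taylor series there is zero.

\begin{proposition}\label{prop:alg}
For every $w\in\R^d\setminus\{0\}$, there is a one-parameter local family $h_t$ such that $t\mapsto w\cdot\cI(h_t)$ is not flat at $0$. If $w$ is not a multiple of $(1,\dots,1)$, the family can be chosen volume-preserving.
\end{proposition}

\begin{proof}
Put $\Theta=w\cdot\Phi(0,\cdot)$ and $\psi=w\cdot\Psi$. Then
\begin{equation}\label{eq:theta}
  \Theta(GU)=\Theta(G)+\sum_iw_i\log|U_{ii}|\quad\text{for upper triangular }U\,,
\end{equation}
and $\psi$ is, up to an additive constant, an average of right translates of $\Theta$ with total weight $\varrho$. Let $a\ne0$ be a smooth function supported in the ball $B_{1/2}$.

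\emph{Case 1: $w$ is not a multiple of $(1,\dots,1)$.} Suppose that $w\cdot\cI(h_t)$ is flat for all volume-preserving one-parameter local families. By restriction to lines, the same holds for any number of parameters. Let $\fg=\mathfrak{sl}_d(\R)$, and let the complexified enveloping algebra $U(\fg)$ act on functions on $\SL_d$ by left-invariant differential operators.

We first show that
\begin{equation}\label{eq:nil}
  E^2\psi\ \text{ is flat at }I\quad\text{for all }E=v\xi^T\text{ with }\xi\cdot v=0\,,
\end{equation}
where $E^2$ is the square in $U(\fg)$. For small $G\in\fg$, let $h_G$ be the time-one map of a divergence-free field that is linear in $G$, is supported in the unit ball and equals $Gx$ on $B_{3/4}$. Then $h_G=e^G$ on $B_{1/2}$. Let $k_t$ be the flow of a divergence-free field $W$ supported in $B_{1/2}$. The function
\[
  w\cdot\big(\cI(h_G\circ k_t)-\cI(h_G)\big)=\int\big(\psi(e^GDk_t)-\psi(e^G)\big)\,dx
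\]
is flat at $(G,t)=0$. For a multi-index $\gamma$, put $\psi_\gamma(G')=\partial_G^\gamma\psi(e^GG')|_{G=0}$, a smooth function on $\GL_d$. Apply $\partial_G^\gamma\partial_t^2$ at $0$. Since $\int D(\partial_t^2k_t)\,dx=0$, we get
\[
  \int D^2\psi_\gamma(I)[DW,DW]\,dx=0\,.
\]
For $|\xi|=1$ and $\xi\cdot v=0$, take the divergence-free field
\[
  W=K^{-2}(v\,\partial_\xi-\xi\,\partial_v)\big(a(x)\sin(K\xi\cdot x)\big)\,,
\]
where $\partial_\xi$ and $\partial_v$ are directional derivatives. Then $DW=-a\sin(K\xi\cdot x)\,E+O(1/K)$. Letting $K\to\infty$ gives $D^2\psi_\gamma(I)[E,E]=0$. As $e^{tE}=I+tE$, this says that $\partial_G^\gamma(E^2\psi)(e^G)=0$ at $G=0$, which proves \eqref{eq:nil}.

The set of matrices $E$ in \eqref{eq:nil} is invariant under conjugation. So the left ideal of $U(\fg)$ generated by their squares is two-sided. These matrices also span $\fg$, so by the Poincar\'e--Birkhoff--Witt theorem, the ideal has finite codimension. By \eqref{eq:nil}, it annihilates the Taylor series of $\psi$ at $I$. This Taylor series therefore generates a \emph{finite-dimensional} $\fg$-module. By Weyl's theorem \cite[\S6.3]{Hum} and Schur's lemma, every central element of $U(\fg)$ is diagonalisable on this module.

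We now compute the action of the centre. A central element $\zeta$ equals a polynomial $\Gamma_\zeta$ in the diagonal matrices of $\fg$, modulo the left ideal generated by the strictly upper triangular matrices. Regard $\Gamma_\zeta$ as a function on $\{\chi\in\R^d:\sum_i\chi_i=0\}$. Harish-Chandra's theorem \cite[\S23.3]{Hum} states that the functions $\Gamma_\zeta$ are exactly the symmetric polynomials in $\chi+\vartheta$, where $\vartheta_i=(d+1)/2-i$. For $2\le l\le d$, choose $\zeta_l$ with
\[
  \Gamma_{\zeta_l}(\chi)=\sum_i\big((\chi_i+\vartheta_i)^l-\vartheta_i^l\big)\,.
\]
This element annihilates constants. By \eqref{eq:theta}, strictly upper triangular matrices annihilate $\Theta$, and a diagonal matrix $G$ sends $\Theta$ to the constant $\sum_iw_iG_{ii}$. So only the linear part of $\Gamma_{\zeta_l}$ contributes to $\zeta_l\Theta$. Central elements commute with right translations, and we obtain
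\[
  \zeta_l\psi=\varrho\,l\sum_i\vartheta_i^{l-1}\bar w_i\,,\qquad\text{where }\bar w_i=w_i-\frac1d\sum_kw_k\,.
\]
This is a constant, so $\zeta_l^2\psi=0$. Diagonalisability forces the constant to be zero. Thus $\sum_i\vartheta_i^{l-1}\bar w_i=0$ for $2\le l\le d$, and trivially for $l=1$. The $\vartheta_i$ are distinct, so Vandermonde's determinant gives $\bar w=0$, a contradiction.

\emph{Case 2: $\sum_iiw_i\ne0$.} This includes all remaining $w$. Take $h_t=\id+tW$ with $W=K^{-1}a(x)\sin(K\xi\cdot x)\,v$, where $v$ and $\xi\ne0$ are arbitrary. As $K\to\infty$, the second derivative of $w\cdot\cI(h_t)$ at $0$ tends to $\frac12Q_\psi(v,\xi)\int a^2$, where
\[
  Q_\psi(v,\xi)=D^2\psi(I)[v\xi^T,v\xi^T]\,.
\]
It suffices to show that this polynomial is not zero. With $\Box=\sum_i\partial_{v_i}\partial_{\xi_i}$, we claim that
\begin{equation}\label{eq:trace}
  \Box^2Q_\psi=-4\varrho\sum_iiw_i\,.
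\end{equation}

One has $(I+tv\xi^T)z=z\big(I+t(z^{-1}v)(z^T\xi)^T\big)$. The operator $\Box$ is invariant under the substitution $(v,\xi)\mapsto(z^{-1}v,z^T\xi)$, and left translates of $\Theta$ again satisfy \eqref{eq:theta}. So it is enough to prove that $\Box^2Q_\Theta=-4\sum_iiw_i$ for every smooth $\Theta$ satisfying \eqref{eq:theta}.

Let $H=D^2\Theta(I)$, and let $E_{ik}$ be the matrix units. Differentiating $\Theta\big((I+sG)(I+tU)\big)$ in $s$ and $t$ gives $H[G,U]=-D\Theta(I)[GU]$ for all $G$ and all upper triangular $U$. Since $D\Theta(I)[E_{ii}]=w_i$, it follows that $H[E_{ii},E_{kk}]=-\delta_{ik}w_i$ and $H[E_{ik},E_{ki}]=-w_{\max(i,k)}$. Hence
\[
  \Box^2Q_\Theta=2\sum_{i,k}\big(H[E_{ii},E_{kk}]+H[E_{ik},E_{ki}]\big)=-2\sum_iw_i-2\sum_i(2i-1)w_i\,,
\]
which proves \eqref{eq:trace}.
\end{proof}

Case~2 is elementary and applies to every individual exponent. Case~1 is needed for conservative systems and for arbitrary linear combinations of exponents.

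Local families can be combined. Given $h^1_t,\dots,h^q_t$, place rescaled copies of them in disjoint balls of equal radius inside the unit ball, and give them independent parameters. The resulting local family satisfies
\begin{equation}\label{eq:sum}
  \cI(h_b)=c\sum_{i=1}^q\cI(h^i_{b_i})\quad\text{with some }c>0\,.
\end{equation}

\begin{theorem}[Flexibility on a fixed minimal invariant set]\label{thm:flex}
Let $f\in\cD$ be regular, let $M$ be a minimal invariant set of $f$, and let $\cU$ be a neighbourhood of $f$ in $\cD$. Consider the maps $g\in\cU$ for which $M$ is still a minimal invariant set. Their Lyapunov spectra on $M$ cover a non-empty open subset of $\cS$.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:resp}, the Taylor coefficients of the curves $\cI(h_t)$ lie in $\cS$. By Proposition~\ref{prop:alg}, they span $\cS$. Put $q=\dim\cS$, and choose families $h^i_t$ and orders $l_i\ge1$ such that the vectors $\partial_t^{l_i}\cI(h^i_t)|_{t=0}$ form a basis of $\cS$. Combine them as in \eqref{eq:sum}. In the Jacobian determinant of $b\mapsto\cI(h_b)$, the coefficient of $\prod_ib_i^{l_i-1}$ is non-zero. By Proposition~\ref{prop:resp}, the same holds for $b\mapsto\lambda(f\circ h_b^\delta)$ when $\delta$ is small. This map is therefore a local diffeomorphism at points arbitrarily close to $0$, and $M$ remains minimal invariant there.
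\end{proof}

\section{Generic dynamical bifurcations}

We call $a_*\in A$ a \emph{merging value} of a family if there are $a_i\to a_*$ and minimal invariant sets of $f_{a_i}$, each of which meets two different minimal invariant sets of $f_{a_*}$.

\begin{theorem}[Generic families]\label{thm:fam}
Assume (H1) and (H2), in either the general or the conservative case. For a residual set of families $(f_a)_{a\in A}$ in $\cF$, the following statements hold.
\begin{itemize}
\item[(i)] For every $a$, the map $f_a$ is regular. It has finitely many ergodic stationary measures, each with a $C^\infty$ density and simple spectrum.
\item[(ii)] The set $A_0$ on which $N(f_a)$ is locally constant is open and dense. Locally on $A_0$, each exponent of each ergodic stationary measure is a $C^\infty$ function of $a$ that has $0$ as a regular value.
\item[(iii)] Every $a_*\in A$ that is not a merging value has a neighbourhood in which the dynamical bifurcation values lie in finitely many $C^1$ hypersurfaces.
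\end{itemize}
\end{theorem}

In the conservative case, the response may first appear at an order higher than two. The next lemma deals with this. Let $u$ be a $C^e$ map between open subsets of $\R^q$, where $e\ge1$, and let $\fm$ be the maximal ideal of $\R[[\beta_1,\dots,\beta_q]]$. We say that $u$ has \emph{multiplicity at most $e$} at $b$ if the ideal generated by $\fm^{e+1}$ and the Taylor polynomials of the components of $u(b+\beta)$ has codimension at most $e$. This is an open condition on the $e$-jet, and it is unchanged when $u$ is multiplied by a non-zero constant.

\begin{lemma}\label{lem:mult}
Let $u(a,b)\in\R^q$ be of class $C^{(q+1)(e+1)}$ on an open subset of $\R^p\times\R^q$. Suppose that $u(a,\cdot)$ has multiplicity at most $e$ at every point. Then $u^{-1}(0)$ lies in countably many $C^1$ submanifolds of dimension $p$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be a $C^{e+1}$ submanifold of dimension greater than $p$, and let $(a_0,b_0)\in\Sigma$ be a zero of $u$. We claim that $u|_\Sigma$ has a non-zero derivative of order at most $e$ at this point.

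In a local algebra of dimension at most $e$, the $e$-th power of the maximal ideal is zero. So among $e$-jets at $(a_0,b_0)$, the components of $a-a_0$ and $u$ generate an ideal that contains $\fm^e$. If the claim fails, restriction to $\Sigma$ gives $\fm_\Sigma^e\subset(a-a_0)+\fm_\Sigma^{e+1}$ in the ring of formal power series in $\dim\Sigma$ variables, where the components of $a-a_0$ are replaced by their Taylor polynomials. By Nakayama's lemma, $\fm_\Sigma^e$ is then contained in a proper ideal with $p$ generators. This contradicts Krull's height theorem \cite[Chapter~11]{AM}.

By the claim, each zero of $u$ on $\Sigma$ is a regular zero of a derivative of order less than $e$ of a component of $u|_\Sigma$, taken in a chart. So these zeros lie in countably many hypersurfaces of $\Sigma$, with a loss of at most $e$ derivatives. Start with the whole domain, and repeat this $q$ times.
\end{proof}

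\begin{proof}[Proof of Theorem~\ref{thm:fam}]
Statement (i) follows from Propositions~\ref{prop:doeblin}, \ref{prop:reg} and~\ref{prop:simple}. The function $N(f_a)$ is upper semicontinuous with values in the positive integers, so $A_0$ is open and dense.

\emph{Step 1: transversality near one map.} Let $f$ be regular, and let $\ell=\lambda^j_k$ be a component of one of the functions in Proposition~\ref{prop:cont}. We claim that $f$ has an open neighbourhood $\cU$ such that, for a generic family, $0$ is a regular value of $a\mapsto\ell(f_a)$ on $\{a:f_a\in\cU\}$.

By Proposition~\ref{prop:alg}, there is a local family for which the $k$-th component $\cI_k(h_t)$ vanishes to a finite order $l$. It is volume-preserving if $d\ge2$. Combine $q=p+1$ copies of it as in \eqref{eq:sum}. The components of $\nabla_b\,\cI_k(h_b)$ generate the ideal $(b_1^{l-1},\dots,b_q^{l-1})$, so this gradient has multiplicity at most $e=l^q$ at $0$. By Proposition~\ref{prop:resp}, the same holds for $\nabla_b\,\ell(f\circ h_b^\delta)$, for some fixed small $\delta$. By Proposition~\ref{prop:cont}(ii), there is a neighbourhood $\cU$ of $f$ such that $\nabla_b\,\ell(g\circ h_b^\delta)$ has multiplicity at most $e$ for all $g\in\cU$ and all small $b$. We may also assume that $\ell$ has any prescribed finite smoothness there.

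Given a family, consider $\ell(a,b)=\ell(f_a\circ h_b^\delta)$ for $f_a\in\cU$ and small $b$. By Lemma~\ref{lem:mult}, the set $\{\nabla_b\ell=0\}$ lies in countably many submanifolds of dimension $p<q$. So its projection to $\R^q$ has measure zero. Outside this set, $\ell$ is a submersion, and we apply Sard's theorem to the projection of $\ell^{-1}(0)$ to $\R^q$. It follows that for almost every small $b$, zero is a regular value of $\ell(\cdot,b)$. On a compact set of parameters mapped into $\cU$, the equations $\ell=0$ and $\nabla_a\ell=0$ define a closed condition, by Proposition~\ref{prop:cont}(ii). Lemma~\ref{lem:baire} now proves the claim.

\emph{Step 2: conclusion.} For each regular $f$, choose one neighbourhood $\cU$ that works for all $j$ and $k$. For each $N$ separately, cover the regular maps with $N(f)=N$ by countably many such neighbourhoods, centred at regular maps with the same $N$. A generic family satisfies (i) and the conclusion of Step~1 for all of them.

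Let $a_*\in A$. Then $f_{a_*}$ lies in one of these neighbourhoods, whose centre has $N=N(f_{a_*})$. The $N$ minimal invariant sets of $f_{a_*}$ are disjoint, so by Proposition~\ref{prop:cont}(i), each of them contains exactly one of the points $p_1,\dots,p_N$.

If $a_*$ is not a merging value, then for $a$ close to $a_*$, no minimal invariant set of $f_a$ contains two of these points. So the spectrum of every ergodic stationary measure of $f_a$ is one of the vectors $\lambda^j(f_a)$, and Step~1 gives (iii).

If $a_*\in A_0$, the same counting applies to all nearby $a$. The spectra of $f_a$ are then exactly $\lambda^1(f_a),\dots,\lambda^N(f_a)$, and $0$ is a regular value of their components. The corresponding stationary measures vary continuously, which determines these branches locally up to their order. Applying Proposition~\ref{prop:cont}(ii) with each nearby $f_a$ as the centre shows that the branches are $C^l$ for every $l$. This proves (ii).
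\end{proof}

Theorem~\ref{thm:one} is the case $p=1$ of (i) and (ii).

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\cD^r$ denote the space of diffeomorphisms in the statement. It contains $\cD$ as a dense subset. By Theorem~\ref{thm:fam} with $A$ a point, a generic $f\in\cD$ is regular, and all its ergodic stationary measures are hyperbolic and have simple spectrum. In particular, the accessible maps are open and dense in $\cD^r$. By Proposition~\ref{prop:doeblin}, $N$ is locally constant on an open and dense subset $\mathcal O$ of the accessible maps. It suffices to show that every such generic $f$ in $\mathcal O$ has a neighbourhood in $\cD^r$ on which the conclusion holds.

Finiteness and absolute continuity hold on all of $\mathcal O$. Suppose that $g_i\to f$ in $\cD^r$, and that each $g_i$ has an ergodic stationary measure $\mu_i$ with a zero or a multiple exponent. By Lemma~\ref{lem:lift}(i), there are lifts $\nu_i$ with $\nu_i(c_{g_i})=\lambda(\mu_i)$. Along a subsequence, $\nu_i$ converges to a stationary measure $\nu$ of $f$. Since $N(g_i)=N(f)$ for large $i$, the projection $\mu$ of $\nu$ is ergodic by Proposition~\ref{prop:doeblin}. By Proposition~\ref{prop:simple}, $\nu$ is the unique lift of $\mu$. As $c_{g_i}\to c_f$ uniformly, we obtain $\lambda(\mu_i)\to\nu(c_f)=\lambda(\mu)$. The entries of $\lambda(\mu)$ are distinct and non-zero, which is a contradiction.
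\end{proof}

\end{document}
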